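\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}
\title{Deterministic Ascending Auctions with Submodular Bidders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study combinatorial auctions in which the seller posts item prices, observes the bundles that the bidders demand, and is never allowed to lower a price. Such auctions are efficient when the valuations are gross substitutes, and lose a polynomial factor of the welfare when the valuations are arbitrary. For submodular valuations it has been open whether they can guarantee a constant fraction of the optimal welfare.

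Our main result is a deterministic ascending auction with anonymous item prices that obtains at least $1/21$ of the optimal welfare for all submodular valuations. It uses polynomially many ordinary demand queries and no other information. The key to the analysis is that for a submodular bidder, pieces of bundles that were demanded at different stages of the auction can be combined, at a loss that is bounded by the posted prices.

We also show that a constant loss cannot be avoided. No ascending item-price auction guarantees a $1-\frac1{2e}+\epsilon$ fraction of the welfare, even with randomization, personalized prices, and any number of queries.
\end{abstract}

\section{Introduction}

Many combinatorial auctions are run as a price clock. The seller announces a price for each item, the bidders say what they would buy, and some of the prices go up. When the valuations are gross substitutes, such a process leads to an efficient allocation \cite{KC,GS,Aus}. The reason is that a bidder never abandons an item because a different item became more expensive, so the seller has no cause to regret a price increase.

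Submodular bidders do abandon items in this way. A price that was raised because of competition may later turn out to be too high, and from then on the seller learns nothing about that item. The usual approximation algorithms for submodular bidders do not face this difficulty, since they ask for values or move prices in both directions \cite{LLN,Von,FV,WL}. In this paper we ask how much of the welfare can be guaranteed when prices can only go up.

\paragraph{Ascending Auctions.}
Blumrosen and Nisan \cite{BN} proposed to view an ascending auction as a way of collecting information. The only restriction is that the prices do not decrease, and the final allocation may be any function of the reports. They proved that for general valuations even this permissive format obtains only a vanishing fraction of the welfare with item prices.

For submodular valuations, the natural routes to a constant factor are blocked. The greedy algorithm of Lehmann, Lehmann and Nisan \cite{LLN} obtains half of the optimum, but it needs marginal values. Fu, Kleinberg and Lavi \cite{FKL} obtain half of the optimum with an ascending process in which a bidder reports what he would \emph{add} to the items he already holds. Viewed as a demand query, this lowers the prices of those items to zero for him, so the process is outside the model. One also cannot hope to stop at prices at which every bidder receives a bundle that he demands: Feldman, Gravin and Lucier \cite{FGL} showed that such outcomes may lose a factor of $\Omega(\sqrt m)$ with $m$ items. Ben-Zwi and Newman \cite{BZN} give a further negative result on reaching envy-free prices by an ascending auction.

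\paragraph{The Model.}
There are $n$ bidders with monotone submodular valuations. The auctioneer posts a non-decreasing sequence of price vectors. At each of them every bidder reports one bundle of maximum profit, with ties broken arbitrarily. At the end the auctioneer allocates the items. As in \cite{BN}, we assume that the reports are sincere and measure the welfare of the allocation.

\paragraph{Results.}
Our main result is that \emph{a deterministic ascending auction with anonymous item prices guarantees $1/21$ of the optimal welfare when the valuations are submodular}. The number of queries is polynomial, and the guarantee holds also with respect to the optimal fractional allocation.

The auction raises prices in directions in which the total profit of the bidders falls quickly. This is a form of the descent method of Ausubel \cite{Aus}, and we search for the directions with multiplicative weights, as in algorithms for fractional packing \cite{PST,GK}. When the search fails it leaves us with a list of demanded bundles in which no item appears too often. We record the list, settle for a slower rate of descent, and continue.

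It remains to turn the lists into an allocation. The bundles overlap, so a bidder will get only part of a bundle that he demanded. We do not know which of its items carry the value, and a deterministic auction cannot rely on the bidder keeping a random part. The standard remedy is that every part of a demanded bundle is worth at least its price (see, e.g., \cite{Dob}). However, the price of a bidder's demand may be a tiny fraction of its value at all times. We therefore let a bidder collect pieces from many lists. Submodularity implies that their contributions add up, except for a correction that equals the \emph{earlier} price of the \emph{later} pieces. Since the lists become sparse at a geometric rate, these corrections are small.

Our second result is that \emph{no ascending item-price auction guarantees more than $1-\frac{1}{2e}\approx0.816$ of the optimal welfare}. Dobzinski and Vondr\'ak \cite{DV} proved this bound for protocols with subexponential communication, and we use their multi-peak valuations. Their theorem does not apply to auctions of unbounded length. We show that a monotone price path, however long, can expose only a bounded number of possible peaks.

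\paragraph{Open Questions.}
We do not determine the best constant, and the gap between $1/21$ and $1-\frac1{2e}$ is wide. The polynomial that bounds the length of our auction has a very large degree, which we did not try to reduce. It would be interesting to obtain a constant factor with a price rule as simple as those used in practice. Finally, our results concern information only. Can a constant factor be obtained in an equilibrium of an ascending auction with strategic bidders?

\section{The Model}

There is a set $M$ of $m\ge2$ items and there are $n$ bidders. Bidder $i$ has a valuation $v_i:2^M\to\mathbb R_+$ that is monotone and satisfies $v_i(\emptyset)=0$. We write $v_i(A|B)=v_i(A\cup B)-v_i(B)$. All valuations are \emph{submodular}: $v_i(A|B)\ge v_i(A|B')$ whenever $B\subseteq B'$. The welfare of an allocation of disjoint bundles $(X_1,\dots,X_n)$ is $\sum_iv_i(X_i)$, and $\OPT$ is the maximum welfare.

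For $p\in\mathbb R_+^M$ let $p(S)=\sum_{j\in S}p_j$. The \emph{profit} of bidder $i$ and the total profit are
\[
u_i(p)=\max_{S\subseteq M}\big(v_i(S)-p(S)\big),\qquad U(p)=\sum_{i=1}^nu_i(p).
\]
A bundle that attains the maximum is \emph{demanded} at $p$. A demand query returns one such bundle, and does not return its value.

\begin{definition}[\cite{BN}]
An \emph{ascending auction} makes demand queries at a finite sequence of price vectors that is non-decreasing in every coordinate, and then outputs an allocation. Each price vector, and the allocation, may depend on all earlier answers. The prices are \emph{anonymous} if a single sequence is used for all bidders, and \emph{personalized} if each bidder has his own non-decreasing sequence.
\end{definition}

The auctioneer needs a unit of money in order to choose the opening prices. We fix it by assuming that $\OPT\ge1$. This holds, for example, if the values are integers and not all zero. No upper bound on the values is assumed to be known.

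\section{What Demand Reports Reveal}

We start with two standard facts about profits.

\begin{lemma}\label{lem-basic}
\begin{enumerate}
\item For every price vector $p$, $\OPT\le p(M)+U(p)$.
\item Let $p'=p+d$ with $d\ge0$. If bidder $i$ demands $S$ at $p$ and $S'$ at $p'$, then
\[
d(S')\le u_i(p)-u_i(p')\le d(S).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, sum $v_i(X_i)\le p(X_i)+u_i(p)$ over an optimal allocation. For the second, $u_i(p)\ge v_i(S')-p(S')=u_i(p')+d(S')$ and $u_i(p')\ge v_i(S)-p'(S)=u_i(p)-d(S)$.
\end{proof}

Although the auctioneer never sees a value, he can measure the loss of profit by raising prices slowly.

\begin{corollary}\label{cor-measure}
Suppose that the prices move from $p$ to $p+d$ in $N$ equal steps, and let $S_r$ be the report of bidder $i$ after step $r$. Then $g=\frac1N\sum_{r=1}^Nd(S_r)$ satisfies
\[
g\le u_i(p)-u_i(p+d)\le g+d(M)/N.
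\]
\end{corollary}
\begin{proof}
Let $S_0$ be demanded at $p$ and sum the second part of Lemma~\ref{lem-basic} over the steps. The lower bound is $g$, and the upper bound is $g+(d(S_0)-d(S_N))/N$.
\end{proof}

The next lemma is the only place where our auction uses submodularity. It bounds the contribution of a part $A$ of a bundle $S$ when the bidder also receives some other items $B$.

\begin{lemma}\label{lem-piece}
For all bundles $A\subseteq S$ and $B$, and every price vector $p$,
\[
v_i(A|B)\ge v_i(S)-u_i(p)-p(S\setminus A)-p(B).
\]
\end{lemma}
\begin{proof}
Let $B'=B\cup(S\setminus A)$. By submodularity and monotonicity,
\[
v_i(A|B)\ge v_i(A|B')=v_i(B\cup S)-v_i(B')\ge v_i(S)-v_i(B').
\]
Finally, $v_i(B')\le u_i(p)+p(B')\le u_i(p)+p(S\setminus A)+p(B)$.
\end{proof}

\section{The Main Result: A Constant Fraction of the Welfare}

\begin{theorem}\label{thm-main}
There is a deterministic ascending auction with anonymous item prices that, for all submodular valuations and every tie-breaking by the bidders, outputs an allocation of welfare at least $\OPT/21$. The numbers of queries and of arithmetic operations are polynomial in $n$, $m$ and $\log(2\,\OPT)$.
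\end{theorem}

We first describe the prices, then the allocation, and then combine the bounds.

\subsection{The Prices}

The auction has $K$ phases, and phase $k$ has a \emph{level} $\lambda_k$. Let $\lambda_0$ be the smallest power of two that is at least $n$. We halve the level until it reaches $\lambda_a=\frac12$. From there on we divide it by four, and stop at the first level $\lambda_K<\frac1m$. Thus the levels are
\[
\lambda_0,\ \dots,\ 2,\ 1,\ \lambda_a=\tfrac12,\ \tfrac18,\ \tfrac1{32},\ \dots,\ \lambda_K,
\]
where $1\le a<K=O(\log(nm))$ and $\lambda_K\ge\frac1{4m}$. We use the parameters
\[
\epsilon=\frac1{200},\qquad
\delta=\frac{\epsilon\lambda_K}{5n^2K},\qquad
\tau=\frac{\delta}{3m^{2/\epsilon}},\qquad
N=\Big\lceil\frac{n}{\epsilon\lambda_K}\Big\rceil .
\]

\paragraph{A probe.} A probe at level $\lambda$ starts from the current prices $q$ and sets $y_j=\tau q(M)/m$ for every item $j$. It then repeats the following for at most $T=\lceil 2n\ln m/(\epsilon^2\lambda)\rceil$ rounds.
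\begin{enumerate}
\item Raise the prices to $q+y$ and query all bidders. Let $\ell_j$ be the number of bidders whose report contains $j$.
\item If $\sum_j\ell_jy_j\ge(1-\epsilon)\lambda\, y(M)$, the probe \emph{succeeds} and ends.
\item Otherwise multiply each $y_j$ by $1+\epsilon\ell_j/n$.
\end{enumerate}
If none of the $T$ rounds succeeds, the probe \emph{fails}. In both cases the prices stay at the last posted vector.

\paragraph{The auction.} Post the opening prices $q^0$, where $q^0_j=\epsilon/m$, and query all bidders. In phase $k=1,\dots,K$, run probes at level $\lambda_k$ until one of them fails. Every price increase inside a probe is carried out in $N$ equal steps, with a query to all bidders after each step. The intermediate queries are used only for the measurement of Corollary~\ref{cor-measure}. The prices are anonymous and never decrease.

Suppose that each bidder has a list of bundles, possibly with repetitions. The \emph{load} of an item is the expected number of bundles that contain it when every bidder picks a uniformly random entry of his list.

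\begin{claim}\label{clm-probe}
Consider a probe of the auction that has level $\lambda$ and starts from prices $q$.
\begin{enumerate}
\item If it succeeds at prices $q+y$, then $U(q)-U(q+y)\ge(1-\epsilon)\lambda\,y(M)$.
\item If it fails, then it raises the sum of the prices by at most $\delta q(M)$, and the lists of reports from its $T$ rounds put a load of at most $\lambda$ on every item.
\end{enumerate}
\end{claim}
\begin{proof}
The first part follows from Lemma~\ref{lem-basic}, which gives $U(q)-U(q+y)\ge\sum_j\ell_jy_j$.

In a failed probe each round multiplies $y(M)$ by at most $1+\epsilon(1-\epsilon)\lambda/n$. Hence after the last update
\begin{equation}\label{eq-growth}
y(M)\le\tau q(M)\exp\big(\epsilon(1-\epsilon)\lambda T/n\big).
\end{equation}
Since $\lambda\le n$, this is at most $\tau q(M)m^{2/\epsilon}e^{\epsilon}\le\delta q(M)$. Let $\bar\ell_j$ be the load of $j$, which is the average of $\ell_j$ over the rounds. As $1+\epsilon x\ge(1+\epsilon)^x$ for $x\in[0,1]$, the final value of $y_j$ is at least $\frac{\tau q(M)}m(1+\epsilon)^{T\bar\ell_j/n}$. Comparing with (\ref{eq-growth}),
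\[
\bar\ell_j\ln(1+\epsilon)\le\frac{n\ln m}{T}+\epsilon(1-\epsilon)\lambda\le\Big(\epsilon-\frac{\epsilon^2}2\Big)\lambda\le\lambda\ln(1+\epsilon).\qedhere
\]
\end{proof}

\begin{claim}\label{clm-length}
The auction ends after polynomially many queries, and at the final prices $U=0$. All failed probes together raise the sum of the prices by at most $\epsilon\OPT/n$, and lower $U$ by at most $\epsilon\OPT$.
\end{claim}
\begin{proof}
We have $0\le U\le n\OPT$. By Claim~\ref{clm-probe}, the successful probes together add at most $2n\OPT/\lambda_K$ to the sum of the prices. Each of the at most $K$ failed probes multiplies this sum by at most $1+\delta$. So the sum is always at most
\[
(1+\delta)^K\big(\epsilon+2n\OPT/\lambda_K\big)\le5n\OPT/\lambda_K .
\]
It starts at $\epsilon$ and every successful probe multiplies it by at least $1+\tau$. Since $1/\tau$, $T$, $N$ and $K$ are polynomial in $n$ and $m$, the bound on the number of queries follows.

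The failed probes add at most $K\delta\cdot5n\OPT/\lambda_K=\epsilon\OPT/n$ to the sum of the prices. By Lemma~\ref{lem-basic} they cost each bidder at most this much profit.

In the last probe, the average over the rounds of $\sum_j\ell_j$ is at most $m\lambda_K<1$. Thus in some round all bidders demand the empty bundle, and from then on $U=0$.
\end{proof}

We now fix the notation for the analysis. Let $p^k$ and $q^k$ be the prices at the start and at the end of the failed probe of phase $k$, and let $p^0=0$. Then
\[
0=p^0\le q^0\le p^1\le q^1\le\dots\le p^K\le q^K,
\]
and the successful probes of phase $k$ take the prices from $q^{k-1}$ to $p^k$. For $1\le k\le K$ define
\[
\Delta^k=p^k-p^{k-1},\qquad c_k=(p^k-q^{k-1})(M),\qquad e_k=(q^{k-1}-p^{k-1})(M).
\]
Thus $\Delta^k(M)=c_k+e_k$. Since $e_1=\epsilon\le\epsilon\OPT$, Claim~\ref{clm-length} gives
\begin{equation}\label{eq-E}
E:=\sum_{k=1}^Ke_k\le2\epsilon\OPT.
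\end{equation}

For $k\ge2$, let $\mathcal L_i^k$ be the list of reports of bidder $i$ in the rounds of the failed probe of phase $k-1$. Let $\mathcal L_i^1$ consist of his report at the opening prices. We will use two properties of these lists:
\begin{itemize}
\item The lists $\mathcal L_1^k,\dots,\mathcal L_n^k$ put a load of at most $\lambda_{k-1}$ on every item.
\item Every bundle in $\mathcal L_i^k$ was demanded at prices between $p^{k-1}$ and $q^{k-1}$.
\end{itemize}

Let $g_i^k$ be the sum of the measurements of Corollary~\ref{cor-measure} for bidder $i$ over all price increases in the successful probes of phase $k$. The auctioneer knows this number, and
\begin{equation}\label{eq-g}
g_i^k\le u_i(q^{k-1})-u_i(p^k)\le g_i^k+c_k/N .
\end{equation}
Let $G_k=\sum_ig_i^k$. By Claim~\ref{clm-probe}, $U(q^{k-1})-U(p^k)\ge(1-\epsilon)\lambda_kc_k$. Since $n/N\le\epsilon\lambda_k$, we get
\begin{equation}\label{eq-G}
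G_k\ge0.99\,\lambda_kc_k
\qquad\text{and}\qquad
U(q^{k-1})-U(p^k)\le G_k+\epsilon\lambda_kc_k\le1.01\,G_k .
\end{equation}

The optimum is bounded by the price increases of the early phases together with the profit lost in the late phases.

\begin{claim}\label{clm-opt}
Let $C=\sum_{k\le a}c_k$ and $G=\sum_{k>a}G_k$. Then
\[
\OPT\le p^a(M)+U(p^a)\le C+1.01\,G+E+\epsilon\OPT .
\]
\end{claim}
\begin{proof}
The first inequality is Lemma~\ref{lem-basic}, and $p^a(M)\le C+E$. From $p^a$ to the end of the auction $U$ falls to zero. It falls by at most $1.01\,G$ in successful probes, by (\ref{eq-G}), and by at most $\epsilon\OPT$ in failed ones.
\end{proof}

\subsection{The Allocation}

\begin{definition}
A \emph{selection} is a set $I$ of pairs $(i,k)$ of a bidder and a phase, with a bundle $S_i^k\in\mathcal L_i^k$ for each pair. Its \emph{score} is
\[
\Phi=\sum_{(i,k)\in I}g_i^k
\;-\sum_{\substack{(i,k),(i',k)\in I\\ i<i'}}\Delta^k\big(S_i^k\cap S_{i'}^k\big)
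\;-\sum_{\substack{(i,k),(i,k')\in I\\ k<k'}}p^k\big(S_i^{k'}\big).
\]
\end{definition}

The second sum charges for conflicts between different bidders in one phase. The third charges for selecting one bidder in several phases. The score depends only on what the auctioneer has observed.

A selection determines an allocation as follows. Each item that belongs to a selected bundle is assigned to the pair $(i,k)\in I$ with the largest $k$ among those whose bundle contains it, with ties broken by the index $i$. The item is then given to bidder $i$.

\begin{claim}\label{clm-score}
The welfare of this allocation is at least the score of the selection.
\end{claim}
\begin{proof}
Let $A_i^k\subseteq S_i^k$ be the items assigned to $(i,k)$, and let $B_i^k$ be the union of the sets $A_i^{k'}$ over the selected pairs $(i,k')$ with $k'>k$. Adding the pieces of each bidder from the latest to the earliest shows that the welfare is $\sum_{(i,k)\in I}v_i(A_i^k|B_i^k)$.

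The bundle $S_i^k$ was demanded at some prices $p$ with $p^{k-1}\le p\le q^{k-1}$. Using (\ref{eq-g}),
\[
v_i(S_i^k)=u_i(p)+p(S_i^k)\ge u_i(q^{k-1})+p^{k-1}(S_i^k)\ge u_i(p^k)+g_i^k+p^{k-1}(S_i^k).
\]
Lemma~\ref{lem-piece}, applied with the prices $p^k$, now gives
\begin{align*}
v_i(A_i^k|B_i^k)&\ge g_i^k+p^{k-1}(S_i^k)-p^k(S_i^k\setminus A_i^k)-p^k(B_i^k)\\
&=g_i^k+\big(p^k(A_i^k)-\Delta^k(S_i^k)\big)-p^k(B_i^k).
\end{align*}
We sum this over $I$. The terms $p^k(B_i^k)$ add up to at most the third sum in $\Phi$.

It remains to bound the terms in parentheses, which we do item by item. Fix an item $j$ that lies in some selected bundle. Let $n_k$ be the number of selected bundles of phase $k$ that contain it, and let $\kappa$ be the last phase with $n_\kappa\ge1$. Since $p_j^\kappa=\sum_{k\le\kappa}\Delta_j^k$, the contribution of $j$ is
\[
p_j^\kappa-\sum_kn_k\Delta_j^k\;\ge\;-\sum_{k:\,n_k\ge1}(n_k-1)\Delta_j^k\;\ge\;-\sum_k\binom{n_k}2\Delta_j^k .
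\]
Summed over the items, the last expression is minus the second sum in $\Phi$.
\end{proof}

We next find two good selections, one for each of the main terms in Claim~\ref{clm-opt}. For now they are random. Whenever a pair $(i,k)$ is selected, its bundle is an independent uniformly random entry of $\mathcal L_i^k$.

Suppose that the bidders are selected for phase $k$ independently of each other, each with probability $\theta$. Then the expected number of selected bundles of this phase that contain a given item is at most $\theta\lambda_{k-1}$. By independence, the expected number of pairs of such bundles is at most $(\theta\lambda_{k-1})^2/2$. So the expected contribution of phase $k$ to the second sum in $\Phi$ is at most
\begin{equation}\label{eq-pairs}
\tfrac12(\theta\lambda_{k-1})^2\,\Delta^k(M).
\end{equation}

\begin{claim}\label{clm-early}
Let each bidder independently choose at most one phase, choosing phase $k\le a$ with probability $\theta_k=1/(2\lambda_{k-1})$. The expected score is at least $(0.98\,C-E)/8$.
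\end{claim}
\begin{proof}
The probabilities are $\frac12,\frac14,\dots$, so their sum is less than $1$. The third sum in $\Phi$ is empty. We have $\theta_k\lambda_{k-1}=\frac12$ and $\theta_k\lambda_k=\frac14$. By (\ref{eq-G}) and (\ref{eq-pairs}), the expected score is at least
\[
\sum_{k\le a}\Big(\frac{0.99\,c_k}4-\frac{c_k+e_k}8\Big)\ge\frac{0.98\,C-E}8 .\qedhere
\]
\end{proof}

\begin{claim}\label{clm-late}
Select each pair $(i,k)$ with $k>a$ independently with probability $\theta=\frac16$. The expected score is at least $0.088\,G-C/162-E/72$.
\end{claim}
\begin{proof}
The expectation of the first sum in $\Phi$ is $\theta G$. Let $Z=\sum_{k>a}\lambda_k\Delta^k(M)$. For $k>a$ we have $\lambda_{k-1}=4\lambda_k\le\frac12$, and so $\lambda_{k-1}^2/2\le\lambda_k$. By (\ref{eq-pairs}), the expectation of the second sum is at most $\theta^2Z$.

By the bound on the loads, the expectation of the third sum is at most
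\[
\theta^2\sum_{a<k<k'}\lambda_{k'-1}\,p^k(M)\le\frac43\,\theta^2\sum_{k>a}\lambda_k\,p^k(M).
\]
Write $p^k(M)=p^a(M)+\sum_{a<r\le k}\Delta^r(M)$. Since $\sum_{k>a}\lambda_k\le\frac16$ and $\sum_{k\ge r}\lambda_k\le\frac43\lambda_r$ for $r>a$, the last expression is at most $\theta^2\big(\frac29p^a(M)+\frac{16}9Z\big)$.

By (\ref{eq-G}), $Z\le G/0.99+\frac18\sum_{k>a}e_k$. Also, $p^a(M)=C+\sum_{k\le a}e_k$. Hence the expected score is at least
\[
\frac G6-\frac1{36}\Big(\frac{25}9Z+\frac29p^a(M)\Big)
\ge\Big(\frac16-\frac{25}{324\cdot0.99}\Big)G-\frac C{162}-\frac E{72},
\]
and the coefficient of $G$ is larger than $0.088$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

Each of the two random selections consists of polynomially many independent choices, each with polynomially many outcomes. Every term of $\Phi$ depends on at most two of these choices and is known to the auctioneer. He can therefore fix the choices one at a time, without further queries, so that the conditional expectation of $\Phi$ never decreases. This gives two selections whose scores are at least the bounds of Claims~\ref{clm-early} and~\ref{clm-late}. The auction outputs the allocation of the one with the higher score. Together with Claim~\ref{clm-length}, this proves the bound on the running time.

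Let $W$ be the welfare of the output. By Claim~\ref{clm-score}, $W$ is at least both bounds. Thus
\begin{align*}
C&\le\frac{8W+E}{0.98}\le8.17\,W+1.03\,E,\\
G&\le\frac{W+C/162+E/72}{0.088}\le11.94\,W+0.24\,E .
\end{align*}
Substituting in Claim~\ref{clm-opt} and using (\ref{eq-E}),
\begin{equation}\label{eq-final}
\OPT\le p^a(M)+U(p^a)\le20.23\,W+2.28\,E+\epsilon\OPT\le20.23\,W+0.028\,\OPT .
\end{equation}
Therefore $\OPT\le21\,W$.\qed

\subsection{An Implication: The Fractional Optimum}

Let $\OPT^*$ be the value of the configuration LP. It maximizes $\sum_{i,S}x_{i,S}v_i(S)$ over $x\ge0$, subject to $\sum_Sx_{i,S}\le1$ for each bidder $i$ and $\sum_i\sum_{S\ni j}x_{i,S}\le1$ for each item $j$.

\begin{proposition}
The auction of Theorem~\ref{thm-main} obtains welfare at least $\OPT^*/21$.
\end{proposition}
\begin{proof}
Multiplying $v_i(S)\le p^a(S)+u_i(p^a)$ by $x_{i,S}$ and summing gives $\OPT^*\le p^a(M)+U(p^a)$. Now apply (\ref{eq-final}) and $\OPT\le\OPT^*$.
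\end{proof}

\section{A Limit on All Ascending Auctions}

We now show that some constant loss is caused by the monotonicity of the prices alone.

\begin{theorem}\label{thm-lower}
For every $\gamma>0$ there are $n$ and $m$ for which no ascending auction obtains expected welfare at least $(1-\frac1{2e}+\gamma)\OPT$ on all instances with submodular valuations. This holds even for randomized auctions with personalized prices and no bound on the number of queries.
\end{theorem}

\begin{proof}
Let $n$ be a large prime, $M=\mathbb F_n^d$ and $s=n^{d-1}$. A \emph{direction} is a nonzero vector $h\in\mathbb F_n^d$ whose first nonzero coordinate is $1$. Its \emph{hyperplanes} are the $n$ sets $\{j:\langle h,j\rangle=b\}$. Each has $s$ items, and two hyperplanes of different directions share $s/n$ items.

For a bundle $S$ and a hyperplane $A$, let $x(S)=|S|/s$ and $z_A(S)=(|S\cap A|-|S\setminus A|)/s$. Given a family of hyperplanes of distinct directions, called \emph{peaks}, and a threshold $\beta_A\ge1/n$ for each peak, define
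\begin{equation}\label{eq-peak}
v(S)=1-\Big(1-\frac{x(S)}2\Big)_+^2+\frac14\sum_A\big(z_A(S)-\beta_A\big)_+^2,
\end{equation}
where $t_+=\max\{t,0\}$. A peak $A$ is \emph{active} at $S$ if $z_A(S)>\beta_A$. These are the multi-peak functions of \cite{DV}, except that the thresholds may differ, so we verify their properties.

\begin{claim}\label{clm-peak}
At most one peak is active at any bundle, and if one is active then $x(S)<2$. The function $v$ is monotone and submodular, $v(\emptyset)=0$, $v(M)=1$, and every marginal value of an item is at most $1/s$.
\end{claim}
\begin{proof}
Extend $x$ and $z_A$ linearly to $[0,1]^M$, and extend $v$ by (\ref{eq-peak}). For two peaks, $z_A+z_B\le2|A\cap B|/s=2/n$, so they are not both active. Also $z_A\le\min\{x,2-x\}$, so an active peak implies $x<2$.

The extension is continuously differentiable. If no peak is active then $s\,\partial_jv=(1-x/2)_+$. If $A$ is active then $s\,\partial_jv=1-x/2\pm(z_A-\beta_A)/2$, with a plus sign exactly when $j\in A$. In both cases $0\le s\,\partial_jv\le1$. As a function of any one coordinate, $\partial_jv$ is continuous and piecewise linear, and none of its slopes is positive. This gives submodularity. The values at $\emptyset$ and $M$ are immediate.
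\end{proof}

Let
\[
L=32n^2,\qquad\eta=\frac1{128n^2L},\qquad R=\Big(\frac{2n}\eta+1\Big)\frac{4n}{\eta^2}.
\]
These numbers do not depend on $d$. Give each bidder his own block of $LR+1$ coordinates, taking $d$ large enough. His \emph{public} peaks are the hyperplanes $\{j:j_r=0\}$ for the coordinates $r$ in his block, each with threshold $1/n$. Let $w_i$ be the resulting valuation.

For a direction $h$ that is not a coordinate direction, let $v_i^h$ be obtained by adding the \emph{hidden} peak $H_i=\{j:\langle h,j\rangle=i\}$ with threshold $2/n$. The sets $H_i$ are disjoint and $v_i^h(H_i)\ge\frac34+\frac14(1-\frac2n)^2\ge1-\frac1n$. So the instance $v^h$ has $\OPT\ge n-1$. Without the hidden peaks the welfare is smaller. The next claim is the bound of \cite{DV}, with a short proof for our setting.

\begin{claim}\label{clm-public}
Every allocation satisfies $\sum_iw_i(X_i)\le(1-\frac1{2e})n+1$.
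\end{claim}
\begin{proof}
Let $c=e^{-1/2}$. If no peak of bidder $i$ is active at $X_i$, then $w_i(X_i)-(1-c)x(X_i)\le c^2$. Otherwise let $A_i$ be the active peak, $a_i=|X_i\cap A_i|/s$ and $b_i=|X_i\setminus A_i|/s$. Then $a_i>b_i$ and $w_i(X_i)\le a_i+b_i-a_ib_i$, so
\[
w_i(X_i)-(1-c)x(X_i)\le c^2-(a_i-c)(b_i-c)\le c^2+c\,(a_i-c)_+ .
\]
Suppose that $\ell$ bidders have an active peak with $a_i>c$. Their peaks use distinct coordinates, and hence cover $ns(1-(1-1/n)^\ell)$ items. By convexity, $(1-1/n)^\ell\ge e^{-\ell/(n-1)}\ge c\,(\frac32-\frac{\ell}{n-1})$. So the sum of $a_i-c$ over these bidders is at most $n(1-\frac32c)+2c$. Since $\sum_ix(X_i)\le n$, the welfare is at most
\[
(1-c)n+c^2n+cn\big(1-\tfrac32c\big)+2c^2=\big(1-\tfrac1{2e}\big)n+\tfrac2e .\qedhere
\]
\end{proof}

Call a set $F\subseteq M$ \emph{balanced} in direction $h$ if $\big||F\cap A|-|F|/n\big|\le\eta s$ for every hyperplane $A$ of direction $h$.

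\begin{claim}\label{clm-chain}
For every chain of subsets of $M$ there are at most $R$ directions in which some set of the chain is not balanced.
\end{claim}
\begin{proof}
Group the sets by size into at most $2n/\eta+1$ intervals of length $\eta s/2$, and pick one representative from each nonempty group. Every set differs from its representative $F$ in at most $\eta s/2$ items. If the set is unbalanced in some direction, then $|\langle\mathbf 1_F,\mathbf 1_A-\frac1n\mathbf 1\rangle|>\eta s/2$ for a hyperplane $A$ of that direction. The vectors $\mathbf 1_A-\frac1n\mathbf 1$ have squared norm at most $s$, and are orthogonal for distinct directions. Since $|F|\le ns$, Bessel's inequality allows at most $4n/\eta^2$ such directions for each representative.
\end{proof}

For prices $p$ and $1\le\ell\le L$, let $F_\ell(p)=\{j:p_j\le\ell/(Ls)\}$. If the prices treat a hidden peak and a public peak alike, the bidder prefers the public one.

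\begin{claim}\label{clm-hidden}
Suppose that $F_1(p),\dots,F_L(p)$ are balanced in direction $h$ and in the direction of some public peak $A$ of bidder $i$. Then $v_i^h$ and $w_i$ have the same demanded bundles at $p$.
\end{claim}
\begin{proof}
We have $v_i^h\ge w_i$, with equality wherever $H_i$ is not active. So it is enough to show that $H_i$ is not active at any bundle that $v_i^h$ demands. Suppose that it is active at a demanded bundle $S$. By Claim~\ref{clm-peak}, $S\subseteq F_L(p)$ and $|S|<2s$.

Let $F_0(p)=\emptyset$, and partition $F_L(p)$ into the classes $Q=F_\ell(p)\setminus F_{\ell-1}(p)$. In each class, $|Q\cap A|$ and $|Q\cap H_i|$ differ by at most $4\eta s$. Form a bundle $S'$ by taking from each class $\min\{|S\cap Q\cap H_i|,|Q\cap A|\}$ items of $A$ and $\min\{|(S\cap Q)\setminus H_i|,|Q\setminus A|\}$ items outside $A$. Prices within a class differ by at most $1/(Ls)$, so $p(S')\le p(S)+2/L$.

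By adding at most $8L\eta s$ items to $S'$ we obtain a bundle $S''$ with $|S''\cap A|=|S\cap H_i|$ and $|S''\setminus A|=|S\setminus H_i|$. The threshold of $A$ is smaller than that of $H_i$ by $1/n$, so $v_i^h(S'')\ge v_i^h(S)+\frac1{4n^2}$. By the bound on marginal values, the profit from $S'$ exceeds the profit from $S$ by at least
\[
\frac1{4n^2}-8L\eta-\frac2L=\frac1{8n^2}>0,
\]
a contradiction.
\end{proof}

Let the bidders break ties by a fixed order on the bundles. Fix the random choices of an ascending auction, run it on $(w_1,\dots,w_n)$, and let $(X_1,\dots,X_n)$ be the output. For each bidder and each $\ell$, the sets $F_\ell(p)$ along his price sequence form a chain. By Claim~\ref{clm-chain}, he has a public peak in whose direction all $L$ of his chains are balanced.

Call a non-coordinate direction $h$ \emph{good} if all $nL$ chains and all the sets $X_i$ are balanced in it. At most $n(L+1)R$ non-coordinate directions are not good. For large $d$ this is at most a $1/n$ fraction of them.

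If $h$ is good, then by Claim~\ref{clm-hidden} and induction on the queries, the auction receives the same answers on $v^h$ and outputs the same allocation. Moreover, $H_i$ is not active at $X_i$. Otherwise
\[
|X_i\cap H_i|-\frac{|X_i|}n\ge\Big(1-\frac1n\Big)s\,z_{H_i}(X_i)>\frac sn>\eta s,
\]
although $X_i$ is balanced. So for good $h$ the welfare is bounded by Claim~\ref{clm-public}. For every other $h$ it is at most $n$.

Averaging over $h$ and over the random choices, there is an instance $v^h$ on which the expected welfare is at most $(1-\frac1{2e})n+2$. Since $\OPT\ge n-1$, the theorem follows by taking $n$ large.
\end{proof}

\end{document}
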